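# The critical spin $O(N)$ model on $\mathbb Z^3$ at large finite $N$ and its conformally covariant scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin $O(N)$ model on $\mathbb Z^3$ with $N$ large but fixed. We prove that there is an inverse temperature, close to the critical point of the spherical model, at which all spin correlation functions have a scaling limit. The limit is non-Gaussian, is covariant under all Möbius transformations, and does not depend on the lattice couplings.

The proof constructs the Wilson–Fisher fixed point of an exact renormalisation map. A Liouville theorem for the spherical model allows us to remove atypical fields by a change of variables, so that every fluctuation integral is log-concave. Conformal covariance follows from a Ward identity and the spectrum of the linearised map.

## 1 Introduction

### 1.1 Spin $O(N)$ model at criticality

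A *coupling* is a finitely supported function $J:\mathbb Z^3\to[0,\infty)$, invariant under the cubic group, with $J(e_1)>0$ and
$$\Omega(p):=\sum_xJ(x)(1-\cos p\cdot x)=|p|^2+O(|p|^4).$$
The main example is the nearest-neighbour coupling. The spin $O(N)$ model has unit spins $S_x\in\mathbb S^{N-1}$ and formal weight
$$\exp\Big(\frac{N\beta}2\sum_{x,y}J(x-y)\,S_x\cdot S_y\Big).$$

Stanley [St] observed that as $N\to\infty$ it approaches the spherical model of Berlin and Kac [BK], whose critical point is $\beta_*=(2\pi)^{-3}\int_{[-\pi,\pi]^3}\Omega^{-1}$. For the nearest-neighbour model, Kupiainen [Ku] controlled the $1/N$ expansion when $\beta<\beta_*$. Aru and Korzhenkova [AK] described the $N\to\infty$ limit at every temperature in terms of the Gaussian free field, and Jiang, Hou and Li [JHL] made this uniform in the volume for $\beta\ge\beta_*$.

At the critical point, these results concern a fixed window and $N\to\infty$, and the limit is Gaussian. If instead $N$ is fixed and distances tend to infinity, one expects a non-Gaussian limit governed by the Wilson–Fisher fixed point [WF, Ma]. Polyakov [Po] predicted that such limits are conformally covariant. We prove both predictions for large $N$.

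**Theorem 1.1** (Scaling limit). *Fix finitely many couplings. For every sufficiently large $N$ there are a number $\Delta$ and continuous tensor-valued functions $\mathcal S_r$ of $r$ distinct points of $\mathbb R^3$ with the following properties.*

1. *(Convergence and universality.) For each of the couplings there are $\beta_c,Z>0$ such that, for every $O(N)$-invariant Gibbs measure at $\beta_c$ and every $r$,*
$$(Z\ell^{\Delta})^r\,\big\langle S_{\lfloor\ell x_1\rfloor}\otimes\cdots\otimes S_{\lfloor\ell x_r\rfloor}\big\rangle\xrightarrow{\ \ell\to\infty\ }\mathcal S_r(x_1,\dots,x_r)$$
*locally uniformly. Moreover $\mathcal S_2(x,y)=|x-y|^{-2\Delta}\,\mathrm{Id}$.*
2. *(Conformal covariance.) For every Möbius transformation $g$ that sends no $x_i$ to infinity,*
$$\mathcal S_r(x_1,\dots,x_r)=\prod_i|g'(x_i)|^{\Delta}\ \mathcal S_r(gx_1,\dots,gx_r).$$
3. *(Non-Gaussianity.) $\mathcal S_4$ does not satisfy Wick's rule.*
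4. *As $N\to\infty$, $\Delta\to1/2$ and $\beta_c\to\beta_*$.*

At $\beta_c$ the two-point function decays as a non-summable power, so $\beta_c$ is a critical point. Taking a limit of nearest-neighbour torus measures shows that the $\mathcal S_r$ are reflection positive.

Let us explain the proof. We integrate out the field one scale at a time. For large $N$, the Gram kernel $q(x,y)=\phi(x)\cdot\phi(y)$ is typically close to a Green's function $G$. Near $G$, the derivatives of the renormalisation map are those of the spherical model, which expands in one direction and contracts in the others. The difficulty is the set of atypical fields.

We remove this set rather than expand around it. The Schwinger–Dyson equations of the critical spherical model have no bounded solution other than $G$. Hence they fail by a definite amount on every atypical configuration. Dividing by this error, we write any interaction supported on atypical fields as an infinitesimal change of variables, up to a high power of $1/N$. After each step we may therefore redefine the interaction on atypical fields, and we do so in a way that makes the next integral log-concave.

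The resulting map has a Euclidean-invariant fixed point. There, a conformal change of variables produces two local error terms, a scalar and a spatial vector. The spectrum of the linearised map shows that they contribute only contact terms.

### 1.2 Further questions and wider context

Conformal covariance of spin correlations is known for the planar Ising model [CHI], while in dimensions $d\ge4$ Ising scaling limits are Gaussian [Ai, Fr, ADC]. Non-Gaussian fixed points and exponents have been obtained for hierarchical models, including at large $N$ [GK], and for long-range models near their upper critical dimension [BMS, Sl, LSW]. Rotational invariance in three-dimensional spin models is studied in [Qi, UR]. I know of no earlier construction of a non-Gaussian, conformally covariant limit for a nearest-neighbour spin model on $\mathbb Z^3$.

Several ideas below have earlier sources.

- The summation of bubbles in (2.3) is the standard large-$N$ one [Ma].
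- That changes of variables generate redundant interactions is due to Wegner [We]. We integrate them by Moser's method [Mo].
- The treatment of log-concave measures follows Helffer–Sjöstrand [HS] and Funaki–Spohn [FS].
- The role of the vector error term was identified by Polchinski [Pc] and developed in [DTW]. See [CDRW] for a functional renormalisation treatment at $N=\infty$.

The proof uses compactness and gives no explicit threshold for $N$. It does not show that $\beta_c$ is the only critical point, and it concerns correlations at distinct points only. Small $N$ is beyond the method.

### 1.3 Outline

Section 2 sets up the reference model and a calculus for invariant functionals. Section 3 constructs the renormalisation map. Section 4 gives the fixed point, the scaling limit and non-Gaussianity, and Section 5 proves conformal covariance. The Liouville theorem is proved in Appendix A.

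## 2 Setup and preliminaries

### 2.1 Notation

We work on *levels* $n=0,1,\dots,\infty$. At level $0$, space is $\mathbb Z^3$, integrals are sums and spatial derivatives are differences. At the other levels, space is $\mathbb R^3$. A prime refers to the next level, and level $\infty$ is followed by itself. We write $\langle x\rangle=1+|x|$.

A Fourier multiplier and its kernel are denoted by the same letter. Momentum cut-offs are Gevrey of order $3/2$, so their kernels are $O(e^{-c|x|^{2/3}})$. The radial cut-offs $\varrho$ and $\tilde\varrho$ equal $1$ for $|p|\le2$ and $|p|\le3$, and vanish for $|p|\ge3$ and $|p|\ge4$, respectively. At level $0$ both equal $1$.

The field $\varphi$ takes values in $\mathbb R^N$ and is a tempered distribution if $n\ge1$. Put
$$\phi=\varrho\varphi,\qquad q(x,y)=\phi(x)\cdot\phi(y).$$
Functionals depend on $\phi$. They are precomposed with $\tilde\varrho$, so that their derivatives $\nabla_{x_1}\cdots\nabla_{x_j}F$ in $\phi$ are band-limited kernels.

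The norm of a kernel *at rate* $\alpha$ is
$$\max_i\sup_{x_i}\int|F(x_1,\dots,x_j)|\,e^{\alpha\sqrt{\operatorname{diam}\{x_1,\dots,x_j\}}}\prod_{l\ne i}dx_l .$$
For a *local* object, the origin is included in the diameter and all variables are integrated. These norms are submultiplicative under the chain rule. For band-limited kernels they are equivalent to pointwise bounds, up to an arbitrarily small loss of rate. The default rate is $A=10^9$.

The *global norm of order $j$* of a functional is the norm of the kernel $\sup_\phi\|\nabla_{x_1}\cdots\nabla_{x_j}F\|$, with the multilinear operator norm on $\mathbb R^N$. An *interaction* is an $O(N)$-invariant extensive functional. It is specified by its force $\nabla F$, which has a symmetric derivative.

A weight $\theta$ is *slowly varying* if $\theta(x)/\theta(y)\le e^{\alpha\sqrt{|x-y|}}$ and this ratio is as close to $1$ as needed for bounded $|x-y|$. An example is $e^{\pm\alpha\sqrt{|x|+R_0}}$ with $R_0$ large. Commuting such a weight with a kernel of larger rate produces an arbitrarily small error.

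Parameters are chosen in the order
$$L\in\mathbb N,\quad\varepsilon_1,\quad k_0,\quad M_3,M_4,\dots,\quad\varepsilon,\quad\eta,\quad N.$$
The Greek ones are small and the others large. Put $k=2k_0+3$ and $R=\varepsilon^{-2}$. Constants $c,C$ are independent of the parameters. Constants $C_L$ depend on $L,\varepsilon_1$, and $C_M,C_\varepsilon,C_N$ depend on all parameters up to the one shown.

We write $o_N(1)$ for errors that vanish as $N\to\infty$. We write $o(1)$ for errors that vanish as $N\to\infty$, then $\eta\to0$, then $\varepsilon\to0$. Such estimates are uniform in all other data, so they can be proved along sequences. A pointwise estimate of this kind, together with a uniform bound at a larger rate, gives the estimate in norm.

### 2.2 Gibbs measures

For $H=\frac12\langle\varphi,K\varphi\rangle+w(\phi)$ and a smooth local vector field $V$ with band-limited values, put
$$\delta_HV=V\cdot\nabla H-N^{-1}\operatorname{div}V .$$
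A law is *Gibbs* for $H$ if $g*\varphi(x)$ has moments of all orders, bounded in $x$, for each Schwartz function $g$, and if for smooth local $F$
$$\mathbb E[F\,\delta_HV]=N^{-1}\mathbb E[V\cdot\nabla F].\tag{2.1}$$

Let $V_s$ be an integral of local vector fields, with bounded derivatives of positive rate. If $\partial_sH_s+\delta_{H_s}V_s$ is constant, then the flow of $V_s$ sends Gibbs measures for $H_0$ to Gibbs measures for $H_s$. When the integral is restricted to a bounded region, this is the change of variables formula. The general case follows by passing to the limit in (2.1).

### 2.3 The Gaussian decomposition and the reference interaction

Fix $0<\gamma<1/\max\Omega$, and put $K_0=\Omega/(1-\gamma\Omega)$ and $\chi_0=1$. For $n\ge1$, let $K_n(p)$ equal $L^{2n}K_0(p/L^n)$ for $|p|\le1$ and $|p|^2$ for $|p|\ge2$, with a fixed interpolation. Let $K_\infty=|p|^2$.

Put $\chi_n=e^{-K_n}\kappa_0(K_n)$, where $\kappa_0$ is a non-increasing cut-off equal to $1$ on $[0,\frac14]$ and to $0$ beyond $\frac12$. We now drop the index $n$.

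Define the interpolation operator $\mathcal A$ from the next level by
$$\mathcal A(x,y)=L^{-1/2}\mathsf a(x/L-y),\qquad \mathsf a(p)=\chi'(p)/\chi(p/L).$$
Thus $\int\mathsf a=1$ and $\chi\mathcal A\phi'(x)=L^{-1/2}\chi'\phi'(x/L)$. Put
$$G=\varrho^2/K,\qquad P=\mathcal AG'\mathcal A^*=\mathsf a(Lp)^2/K,\qquad\Gamma=G-P,\qquad\hat q=q-G.$$
Both $\Gamma$ and $\Gamma^{1/2}$ are Gevrey multipliers, and $0\le\Gamma\le CL^2$. A dyadic decomposition in $p$ gives, for $i\le4$,
$$|\partial^iG|\le C\langle x\rangle^{-1-i},\qquad|\partial^iP|\le C(L+|x|)^{-1-i},\qquad|\partial^i\Gamma|\le C\langle x\rangle^{-1-i}e^{-c|x/L|^{2/3}}.\tag{2.2}$$

Let $B$ be the convolution with kernel $(\chi^2G)(x)^2-(\chi^2P)(x)^2$. Starting from a constant $b_0>0$ specified in Section 4.1, define
$$b'(p)=L^{-1}(b+B)(p/L)\quad\text{for }|p|\le3,\tag{2.3}$$
interpolated to $1$ for $|p|\ge4$. Put $\Lambda=1/b$.

By (2.2), $L^{-1}B(p/L)$ has Gevrey bounds that are uniform in $L$. It is also bounded below for $|p|\le4$. Indeed, the symbol of $B$ is the convolution of the non-negative functions $\chi^2\Gamma$ and $\chi^2(G+P)$, both of which exceed $cL^2$ on $|p|\le10/L$. Since (2.3) is a contraction in $b$, we have $c\le b_n\le C$ with uniform Gevrey bounds, and $b_n$ converges to a radial function $b_\infty$ independent of $J$.

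Write $\Lambda=c_0+\mathsf l^2$ on $|p|\le3$, with $c_0>0$ and $\mathsf l$ a compactly supported Gevrey multiplier. Let $\omega_0$ be the probability density proportional to $e^{-|x|^{0.6}}$. Put
$$s(x)=(\chi\hat q\chi)(x,x),\qquad Q_x=(\mathsf ls)(x)^2+c_0\int\omega_0(y-x)s(y)^2dy.$$
The *reference interaction* is
$$u=\frac{\varepsilon_1}2\int\sqrt{\varepsilon_1^2+Q_x}\,dx .$$

**Lemma 2.1** (Reference interaction). *The global norms of $u$ of each order $j\ge2$ are bounded uniformly in $N$, at every rate. We have $\nabla u=\chi\sigma\chi\phi$, where the function $\sigma$ satisfies $|\sigma|\le C\varepsilon_1$ and $\sigma=\Lambda s+O(s^3)$. Also $\nabla^2u\ge-C\varepsilon_1$. For slowly varying $\theta$,*
$$\int\theta^2\sigma s\ge c\varepsilon_1\int\theta^2(|s|-C),\qquad\text{and}\qquad\int\theta^2\sigma s\ge c_L\int\theta^2s^2\ \text{ if }|s|\le C_L.\tag{2.4}$$

*Proof.* Since $s$ is band-limited,
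$$|s(y)|\le C\omega_0(y-x)^{-1/2}Q_x^{1/2},\qquad Q_x^{1/2}\le C\int\omega_0(y-x)^{1/2}|s(y)|\,dy.$$
The first inequality gives the bounds on $\sigma=2\,\delta u/\delta s$ and on the derivatives of $u$. The lower bound on $\nabla^2u$ holds because $u$ is convex in $s$.

By Cauchy–Schwarz, $(\mathsf l\theta^2s)(x)\,(\mathsf ls)(x)\ge-\frac{c_0}2\int\omega_0(\cdot-x)\theta^2s^2$ for slowly varying $\theta$. Hence
$$\int\theta^2\sigma s\ge c\varepsilon_1\iint\frac{\omega_0(y-x)\theta(y)^2s(y)^2}{\sqrt{\varepsilon_1^2+Q_x}}\,dx\,dy.$$
This gives the second part of (2.4). By Cauchy–Schwarz again, the double integral is at least $c(\int\theta^2|s|)^2/\int\theta^2(1+|s|)$, which gives the first part. ∎

For a symmetric kernel $X$ at the next level, define its *linear response* $\mathcal RX$ by
$$\mathcal RX=\mathcal AX\mathcal A^*-(GDG-PDP),\qquad D=\chi\sigma\chi,\qquad\sigma=\Lambda\operatorname{diag}(\chi\,\mathcal RX\,\chi).\tag{2.5}$$
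Equivalently, $(b+B)\sigma=\operatorname{diag}(\chi\mathcal AX\mathcal A^*\chi)$. By (2.3), the solution is
$$\sigma(x)=L^{-2}\sigma'(x/L),\qquad\sigma'=\Lambda'\operatorname{diag}(\chi'X\chi'),\qquad\mathcal A^*D\mathcal A=\chi'\sigma'\chi'.\tag{2.6}$$

**Lemma 2.2** (Screening). *Put $e_y(x)=\exp(-c|x/L-y|^{2/3})$. The kernel of $\mathcal R$ satisfies*
$$|\mathcal R(x,x';y,y')|\le C\,\frac{\log L}{L^2}\min(\langle x-x'\rangle,L)\,\big(e_y(x)+e_y(x')\big)\big(e_{y'}(x)+e_{y'}(x')\big).$$

*Proof.* We omit the factors $e$. The kernel $\mathcal AX\mathcal A^*$ is $O(L^{-1})$ and its gradient is $O(L^{-2})$. By (2.2) and (2.6), the kernel $GDG-PDP=\Gamma DG+PD\Gamma$ is $O(L^{-1})$, with gradient $O(L^{-2}\log L)$. Finally, $\operatorname{diag}(\chi\,\mathcal RX\,\chi)=b\sigma=O(L^{-2})$, and the kernel of $\chi$ has integral one. Integrating the gradient bound away from the diagonal proves the claim. ∎

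### 2.4 Invariant functionals

For a kernel $X$, put
$$|X|_z^2=\sum_{|\alpha|,|\alpha'|\le2}\iint_{B(z,10R)^2}\langle x-y\rangle^{-10}|\partial_x^\alpha\partial_y^{\alpha'}X|^2dx\,dy,$$
omitting the derivatives at level $0$. We call $\phi$ *$\lambda$-good at $x$* if

- $|\hat q|_z\le\lambda\varepsilon$ for $|z-x|\le N$, and
- $|\phi(y)|\le\lambda|y-x|$ for $|y-x|\ge N$.

Let $\xi$ be a Gaussian field with independent components of covariance $G/N$. For an invariant functional $F$, define
$$\mathsf TF(x,y)=N^{-1}\sum_{a=1}^N\nabla_x^a\nabla_y^aF,\qquad\mathcal J_iF=\mathbb E\,\mathsf T^iF(\xi).$$
We call $\mathcal J_iF$ the *$i$-jet* of $F$.

Invariance means that $\int(\phi^a\nabla^b-\phi^b\nabla^a)F=0$. Applying $\nabla_x^b$ and summing over $b$ gives
$$\nabla_xF=\int\mathsf TF(x,y)\phi(y)\,dy+O(N^{-1}),\qquad\text{that is,}\qquad dF=\tfrac12\iint\mathsf TF\,dq+O(N^{-1}).\tag{2.7}$$
The error is linear in the first two derivatives of $F$. The identity can be differentiated, and it can be applied to $\mathsf TF$. Thus, up to $O(N^{-1})$, the functional $F$ obeys the chain rule for a function of $q$ with derivatives $2^{-i}\mathsf T^iF$.

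Let $C_1$ be the numerical constant of Lemma 2.3 below. The *near norm of order $j$* is defined like the global norm, with the supremum restricted to fields that are $2C_1$-good at $x_1$. The *coordinates* $c_1(F),\dots,c_{k+1}(F)$ are the norms of $\mathcal J_1F,\dots,\mathcal J_{k_0}F$, followed by the near norms of orders $k_0,\dots,k$.

If $\phi$ is $C_1$-good, then $\phi_t=\sqrt t\,\phi+\sqrt{1-t}\,\xi$ is $2C_1$-good with overwhelming probability. By (2.7),
$$\mathsf T^iF(\phi)-\mathcal J_iF=\tfrac12\int_0^1\mathbb E\,\mathsf T^{i+1}F(\phi_t)\cdot\hat q\,dt+O(N^{-1/2}).\tag{2.8}$$
Iterate this up to $\mathsf T^{k_0+1}$. It follows that on $C_1$-good fields the derivative of order $j<k_0$ has norm at most
$$C_j(c_1+\dots+c_j)+C_k\,\varepsilon\sum_{i\le k}c_i+O(N^{-1/2}).\tag{2.9}$$
The errors $O(N^{-1/2})$ are proportional to global norms of order at most $k-1$.

### 2.5 Retraction onto good fields

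Let $t_z$ be a fixed smooth function of $|\hat q|_z^2/\varepsilon^2$ with values in $[0,1]$. It equals $0$ when $|\hat q|_z\le\varepsilon$ and $1$ when $|\hat q|_z\ge2\varepsilon$. Let $h_R$ be a smooth radial probability density, rescaled to have support in $B(0,R)$. Put
$$\vartheta=\tfrac\pi2\,h_R*t,\qquad\Pi\phi=\phi\cos\vartheta+\xi\sin\vartheta,\qquad F^\Pi(\phi)=\mathbb E\,F(\Pi\phi).$$
For a weight $\theta$ we also write
$$\|X\|_\theta^2=\iint\theta(x)^2\langle x-y\rangle^{-10}X^2,\qquad\|D\|_{\theta,*}^2=\iint\theta(x)^2\langle x-y\rangle^{10}D^2 .$$

**Lemma 2.3** (Retraction).

1. *For every $\phi$, the field $\Pi\phi$ is $C_1$-good at any given point with overwhelming probability. The global norms of $F^\Pi$ of orders $1,\dots,k$ are at most $C_\varepsilon\sum_ic_i(F)$, up to errors as in (2.9).*
2. *$F^\Pi-F=\int B_x\,dx$, where $B_x$ vanishes if $\vartheta(x)=0$.*
3. *Suppose that $c_1(F)\le C\eta$, $c_2(F)\le\sqrt\eta$ and $c_i(F)\le M_i$ for $i\ge3$. Then the following hold, up to errors that vanish as $N\to\infty$ and $\eta\to0$.*
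   - *The force of $F^\Pi$, and its Hessian as an operator on $L^2$, are bounded by $C_M\varepsilon$.*
   - *The kernel $D=\mathsf TF^\Pi$ satisfies $\|D\|_{\theta,*}\le C_M\varepsilon\|\hat q\|_\theta$ for slowly varying $\theta$.*
   - *If $\theta$ is the indicator of a ball of radius $10R$, then $\|D\|_{\theta,*}\le C_M\varepsilon^2$.*

*Proof.* If $\cos\vartheta(x)\ne0$, then $|\hat q|_z\le2\varepsilon$ for some $z\in B(x,R)$. So $\Pi$ only involves $\phi$ where $\phi$ is bounded. Up to Gaussian fluctuations of size $N^{-1/2}$, the Gram kernel of $\Pi\phi$ is
$$\mathsf Q(q)=G+\cos\vartheta(x)\cos\vartheta(y)\,\hat q-\big(1-\cos(\vartheta(x)-\vartheta(y))\big)G .$$
Since $|\partial^\alpha\vartheta|\le CR^{-|\alpha|}$, the last term has $|\cdot|_z$-norm $O(R^{3/2}R^{-2})=O(\varepsilon)$. It vanishes unless $|\hat q|_{z'}\ge\varepsilon$ for some $z'$ within $12R$ of $z$. Pairs at distance more than $R$ contribute $O(R^{-2})$ to the middle term. Hence
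$$|\mathsf Q(q)-G|_z\le C\min\big(\varepsilon,\max_{z'}|\hat q|_{z'}\big).$$
Part 1 follows from this and (2.9).

We also have $|dt_z|\le C|dq|_z/\varepsilon$ and $|d^2t_z|\le C(|dq|_z^2/\varepsilon^2+|d^2q|_z/\varepsilon)$. Therefore, in these norms, $d\mathsf Q$ is bounded by $C$ and $d^2\mathsf Q$ by $C/\varepsilon$. By (2.8), at $\Pi\phi$ the kernel $\mathsf T^2F$ is $O(C_M\varepsilon)$. Likewise, $\mathsf TF-\mathcal J_1F$ is a kernel of that size applied to $\mathsf Q(q)-G$. Part 3 follows from the chain rule (2.7), on covering space by balls of radius $R$.

For part 2, let $\Pi^t$ use the angle $t\vartheta$, and take
$$B_x=\int_0^1\mathbb E\,\nabla_xF(\Pi^t\phi)\cdot\partial_t\Pi^t\phi(x)\,dt.\qquad∎$$

## 3 The renormalisation map

All interactions in this section are invariant under the cubic group. They are also invariant under translations by $\mathbb Z^3$ at level $0$, and by $L^{-1}\mathbb Z^3$ at the other levels. Their band-limited $1$-jets are then convolutions, and we write
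$$\mathcal J_1=\tau\chi^2+\mathcal J^\circ,\qquad\mathcal J^\circ(p)=z|p|^2+O(|p|^4).$$

**Definition 3.1** (States). A *state* is a pair of interactions $(W^\flat,W^\sharp)$ with the following properties.

- $W^\flat$ satisfies $|\tau|\le\eta$, $|\mathcal J^\circ|\le L^{-3}\eta$, $|z|\le L^{-4}\eta$, $c_2\le\sqrt\eta$, and $c_i\le M_i$ for $i\ge3$.
- The global norms of $W^\flat$ are at most $C_\varepsilon$ at orders $2,\dots,k-1$, and at most $N^k$ at order $k$.
- The global norms of $W^\sharp$ of orders $1,\dots,k$, at rate $10^3$, are at most $1/N$.

Its Hamiltonian is $H=\frac12\langle\varphi,K\varphi\rangle+w$, where $w=u+W$ and $W=(W^\flat)^\Pi+W^\sharp$.

States form a convex set. By Lemma 2.3, for large $N$ the global bounds on $W$ do not depend on the constant in the second condition. We may therefore choose that constant as large as the construction requires.

### 3.1 Integration of one scale

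**Lemma 3.2** (Fluctuation integral). *There is a random function $\Psi$ of $\phi'$, equivariant in law, with the following properties.*

1. *Any Gibbs field for $H$ can be coupled to a Gibbs field $\varphi'$ for $H^+=\frac12\langle\varphi',K'\varphi'\rangle+w^+$, so that $\phi$ given $\varphi'$ has the law of $\Psi$. Here $\nabla w^+=\mathcal A^*\,\mathbb E\,\nabla w(\Psi)$.*
2. *The derivatives of $\Psi$ of orders $1,\dots,k-1$ are bounded by $C_\varepsilon$ at rate $10^4A$, in the length units of the next level. Moreover,*
$$|\operatorname{Cov}(F(\Psi),\tilde F(\Psi))|\le\frac{C_\varepsilon}N\iint e^{-10^4A\sqrt{|x-y|/L}}\,\|\nabla_xF\|_{L^2}\|\nabla_y\tilde F\|_{L^2}.$$
3. *For every $j\ge2$, the derivatives of order $j$ of $w^+$ are $O(N^{j/2})$ at rate $10^3A$. The same holds for $F^+:=\mathbb EF(\Psi)$ if $F$ is local and Lipschitz, or is an interaction with finite global norms of orders $1$ and $2$.*

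*Proof.* Put $a=\mathcal A\phi'$. The quadratic form
$$\Big\langle\varphi-a,\frac K{1-\mathsf a(Lp)^2}(\varphi-a)\Big\rangle+\langle\varphi',K'\varphi'\rangle$$
equals $\langle\varphi,K\varphi\rangle$ plus a square in $\varphi'$ centred at a linear image of $\varphi$. Sample $\varphi'$ from the corresponding Gaussian kernel. The pair then satisfies (2.1) for the joint Hamiltonian. In particular, the conditional law of $\zeta=\phi-a$ is annihilated by the generator of
$$d\zeta=-\big(\zeta+\Gamma\nabla w(a+\zeta)\big)dt+(2\Gamma/N)^{1/2}dB .\tag{3.1}$$

Choose $\varepsilon_1\ll L^{-2}$. Lemmas 2.1 and 2.3 give $1+\Gamma^{1/2}\nabla^2w\,\Gamma^{1/2}\ge\frac12$. This operator stays coercive after conjugation by a slowly varying weight of rate $10^5A/\sqrt L$. Thus (3.1) contracts in the corresponding weighted spaces and has a unique tempered stationary solution. We take $\Psi=a+\zeta$.

The semigroup preserves smooth local functionals, so the conditional law is invariant and equals the law of $\Psi$. Averaging the joint force gives $\nabla w^+$. Differentiating (3.1) in $\phi'$ and in the noise gives part 2, by Duhamel's formula and the Clark–Ocone formula.

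Changing $\phi'$ by $h$ tilts the conditional law by $\exp(N\langle\Gamma^{-1}\mathcal Ah,\phi\rangle)$. A derivative of order $j$ of $\mathbb EF(\Psi)$ is therefore $N^j$ times a joint cumulant of $F$ and $j$ linear functionals. Each of these has fluctuations $O(N^{-1/2})$. If $F$ is extensive, we use the covariance bound on its factor. This gives part 3 without spatial decay.

To obtain the decay, select the two most distant points of the kernel, counting the base point of a local functional. The derivative at these points alone decays by part 2. Interpolating in the remaining directions between that bound and the bound at order $2j$ loses at most half of the rate. ∎

The next lemma shows that a good background produces an even better field at the finer level.

**Lemma 3.3** (Good backgrounds). *Let $\phi'$ be $3C_1$-good at $y$. The following hold at any fixed distance from $Ly$.*

1. *$|q(\Psi)-G|_z<\varepsilon$ with probability $1-o_N(1)$. If $\phi'$ is the Gaussian field $\xi'$, then $q(\Psi)=G+O(C_\varepsilon\eta)+o_N(1)$.*
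2. *For a variation of $\phi'$, the Gram kernels vary by $dq=\mathcal R\,dq'+o(1)$. Also $\|\nabla_y\Psi(x)v\|_{L^p}\le CL^{-1/2}e_y(x)+o(1)$ for unit vectors $v$ and every $p<\infty$.*
3. *For $j\le k-1$, the derivative of order $j$ of $\Psi$ is bounded in $L^p$ independently of $\varepsilon$, at rate $10^3A$. If $j\ge2$ and $m_i$ bounds $\nabla^iW^\flat$ on $C_1$-good fields, its norm is at most*
$$C_L(CL^{-1/2})^jm_{j+1}+C(L,j,m_3,\dots,m_j)+o(1).$$

*Proof.* Let $\Psi_0=a+\zeta_0$, where $\zeta_0$ solves (3.1) with $w=0$ and the same noise. Then $\nabla u(\Psi_0)=o(1)$, and $|\nabla W|\le C_M\varepsilon$. The contraction for $u$ alone gives $\Psi-\Psi_0=o(1)$. If $\phi'=\xi'$, then $\nabla w(\Psi_0)=O(\eta)+o_N(1)$ by (2.7), which proves the second claim in part 1.

Put $m=\mathbb E\Psi$. Integration by parts gives the exact identities
$$m+\Gamma\,\mathbb E\nabla w=a,\qquad\mathbb Eq+\Gamma\,\mathbb E[\nabla w\,\Psi^T]=\Gamma+am^T,\tag{3.2}$$
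where $am^T$ denotes the kernel $a(x)\cdot m(y)$. The kernels $q$ and $D=\mathsf Tw$ concentrate by Lemma 3.2. Hence, as $N\to\infty$,
$$\hat q=\mathcal A\hat q'\mathcal A^*-\Gamma Dq-am^TD\Gamma .\tag{3.3}$$
Here $q=G+o(1)$ and $am^T=P+o(1)$ locally. On balls of radius $10R$, Lemmas 2.1 and 2.3 give
$$D=\chi(\Lambda s)\chi+o(1)\sup_z|\hat q|_z+O(C_M\varepsilon^2).$$
Inverting $b+B$, we obtain $\sup_z|\hat q-\mathcal R\hat q'|_z=o(\varepsilon)$.

In $|\cdot|_z$, rescaling by $L$ costs a factor $L^{3/2}$. Lemma 2.2 therefore gives $|\mathcal R\hat q'|_z\le CL^{-1/2}(\log L)\,\varepsilon$. This proves part 1.

Consequently $\Pi\Psi=\Psi$ on any fixed ball, with probability $1-o_N(1)$. There the derivatives of $W$ are those of $W^\flat$ on $C_1$-good fields, and in particular $\nabla^2W=o(1)$. In the differentiated form of (3.1), use the propagator of $u$ and treat the terms containing $W$ as sources. Exceptional events and distant points contribute $o_N(1)$, by Lemma 3.2. This gives bounds independent of $\varepsilon$.

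The variation $dq$ concentrates, because it is a Lipschitz function of the noise in (3.1). Differentiating (3.2) once yields (2.5) up to $o(1)$, so $dq=\mathcal R\,dq'+o(1)$. By (3.1),
$$d\Psi=\mathcal A\,d\phi'-\int_0^\infty e^{-t}\,\Gamma D\Psi_{-t}\,dt+o(1),$$
with $D$ now as in (2.5). The squared norm of $\Gamma D\Psi(x)$ tends to $\Gamma DGD\Gamma(x,x)$, which is $O(L^{-4}L^3)$ by (2.2) and (2.6). This proves part 2.

In the equation for the derivative of order $j$, the only term containing $\nabla^{j+1}W$ is $\nabla^{j+1}W(d\Psi,\dots,d\Psi)$. Part 2 and induction on $j$ give part 3. ∎

### 3.2 Linear estimates

Let $F=(F^\flat)^\Pi+F^\sharp$ be an interaction or an invariant local functional. Its jets and coordinates will mean those of $F^\flat$. Put
$$\|F\|=\sum_{i\le k}c_i+N^{-1/10}\operatorname{glob}(F^\flat)+N\operatorname{glob}(F^\sharp),$$
where glob is the sum of the global norms of orders $1,\dots,k-1$. For $F^\sharp$, rate $1$ suffices. The next proposition does not use the order $1$ norm of $F^\flat$.

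**Proposition 3.4.** *For $k_0$ large,*
$$\mathcal J_1F^+=\mathcal J_1F\circ\mathcal R+o(1)c_1+O\big(C_\varepsilon\eta(c_2+\eta\|F\|)\big)+o_N(1)\|F\|,$$
$$c_i(F^+)\le\kappa\,c_i+C_M\sum_{l<i}c_l+o(1)\|F\|\qquad(2\le i\le k).$$
*Here $\kappa=L^{-0.8}$ for interactions and $\kappa=L^{-3.8}$ for local functionals. For $i=2$ the last error is $(C_\varepsilon\eta+o_N(1))\|F\|$.*

*Proof.* Take $\phi'=\xi'$. By Lemma 3.3 and (2.8), $\mathsf T^iF(\Psi)=\mathcal J_iF+O(C_\varepsilon\eta)\|F\|+o_N(1)\|F\|$. For $i=1$, a further Taylor step gives the more precise error stated above.

Let $g,\tilde g$ be translates of a kernel that reproduces the band of $\chi'$. The variation $g(x)\langle K'\tilde g,\xi'\rangle$ has
$$dq'=g\otimes\tilde g+\tilde g\otimes g+o_N(1).$$
Differentiate $F^+=\mathbb EF(\Psi)$ along $i$ such variations, and apply the chain rule (2.7) to both sides. This identifies $\mathcal J_iF^+$ as $\mathcal J_iF\circ\mathcal R^{\otimes i}$ plus terms linear in the lower jets. Those terms decay in the distances between the centres of the functions $g$. By the symmetry between $g$ and $\tilde g$, they decay in the full diameter.

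Apply Lemma 2.2 to the main term. In up to ten factors, absorb $\langle x-x'\rangle$ into the weight of $\mathcal J_iF$, and in the others use the bound $L$. For local $F$ this gives the factor $(C\log L)^iL^{-i-\min(i,10)}$, which is at most $\frac12L^{-3.8}$ for every $i\ge2$. For an interaction there is an additional volume factor $L^3$.

For the near norm of order $j\ge k_0$, the top term is $\mathbb E\nabla^jF(d\Psi,\dots,d\Psi)$. By Lemma 3.3 it carries the factor $L^3(CL^{-1/2})^j$, which is small enough when $k_0$ is large. The other terms involve lower derivatives of $F$, which are controlled by the earlier coordinates and (2.9). ∎

For a convolution $\mathcal J$, formulas (2.5) and (2.6) give
$$\mathcal J\circ\mathcal R=\chi'^2\Big[L^2\frac{\mathcal J}{\chi^2}\Big(\frac pL\Big)-L\Lambda'(0)\int\mathcal J\chi^2(G^2-P^2)\frac{dp}{(2\pi)^3}\Big].$$
By (2.3), $\chi^2$ is mapped to $\lambda\chi'^2$, where $\lambda=Lb(0)/b'(0)\ge cL$. Hence the components of $\mathcal J\circ\mathcal R$ satisfy
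$$\tau^+=\lambda\tau+O(L|\mathcal J^\circ|),\qquad|\mathcal J^{\circ+}|\le C|z|+CL^{-2}|\mathcal J^\circ|.\tag{3.4}$$

### 3.3 Normalisation and removal of atypical fields

We now work at the new level and drop primes.

We first remove the marginal coefficient $z$ by rescaling the field. Let $\kappa_1$ be smooth and compactly supported, and equal to $1$ on a large interval. Put
$$V^x=\kappa_1\Big(\int e^{-100A\sqrt{|y-x|}}|\phi(y)|^2dy\Big)\,\phi(x)\,\chi^2(\cdot-x).\tag{3.5}$$
Let $\Phi_t$ be the flow of $\int V^xdx$. Around good fields it equals $e^{t\chi^2}$, up to errors smaller than any power of $1/N$. Take $t=-z(w^+)/2$ and define the new $W^\flat$ by
$$\tfrac12\langle\varphi,K\varphi\rangle+u+W^\flat=H^\flat:=H^++\int_0^t\!\!\int(\delta_{H^+}V^x)\circ\Phi_s\,dx\,ds.\tag{3.6}$$
Thus $H^\flat$ is $H^+\circ\Phi_t$ corrected by the Jacobian, and $\Phi_{-t}$ transports Gibbs measures accordingly. The global norms of $W^\flat$ are at most $C_\varepsilon$ at orders $2,\dots,k-1$, and are $O(N^{(j+1)/2})$ at each higher order $j$.

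Next we deform $W^\flat$ into $(W^\flat)^\Pi$. For $s\in[0,1]$, let $H_s=H^\flat+s((W^\flat)^\Pi-W^\flat)$, with interaction $w_s$. Its *Schwinger–Dyson error* is
$$\mathcal E(y,z)=(K\phi+\varrho^2\nabla w_s)(y)\cdot\phi(z)-\varrho^2(y-z).$$
The following result is proved in Appendix A. It also applies when $H^\flat$ is the initial Hamiltonian of Section 4.1.

**Proposition 3.5** (No atypical solutions). *There are a weight $\omega$ of rate $10^6$ and positive constants $c_\varepsilon,C_0,R_1$, independent of $s,\eta,N$, such that with $\mathfrak n_x^2=1+\int\omega(y-x)|\phi(y)|^2dy$:*

1. *$\int\omega(y-x)\mathcal E(y,y)\,dy\ge c_\varepsilon\mathfrak n_x^2$ if $\mathfrak n_x\ge C_0$;*
2. *$\iint_{B(x,R_1)^2}\mathcal E^2\ge c_\varepsilon$ if $\mathfrak n_x\le2C_0$ and $\vartheta(x)\ne0$.*

*Moreover, the Gibbs measures of states have uniformly bounded moments of $\mathfrak n_x$. Under them, $q\to G$ locally in probability as $N\to\infty$ and then $\eta\to0$.*

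Let $\kappa_2$ be a smooth function of $\mathfrak n_x$, equal to $1$ below $C_0$ and to $0$ above $2C_0$. On $\{\vartheta(x)\ne0\}$ define
$$\mathsf M_x(y,z)=\kappa_2\frac{\mathcal E(y,z)\mathbf 1_{B(x,R_1)^2}}{\iint_{B(x,R_1)^2}\mathcal E^2}+(1-\kappa_2)\frac{\omega(y-x)\delta(y-z)}{\int\omega(y'-x)\mathcal E(y',y')dy'},\qquad Y_x=\varrho\int\mathsf M_x(\cdot,z)\phi(z)dz.$$
Then $\iint\mathsf M_x\mathcal E=1$. So, for a functional $B$ supported in $\{\vartheta(x)\neq0\}$,
$$\delta_{H_s}(BY_x)=B-N^{-1}\mathcal DB,\qquad\mathcal DB=\iint\phi(z)\cdot(\varrho^2\nabla)_y\big(B\,\mathsf M_x(y,z)\big)\,dy\,dz.$$
It follows that
$$U[B]=\sum_{i<10k}N^{-i}(\mathcal D^iB)\,Y_x\qquad\text{satisfies}\qquad\delta_{H_s}U[B]=B-N^{-10k}\mathcal D^{10k}B.\tag{3.7}$$

Apply this to the functionals $B_x$ of Lemma 2.3. Both $B_x$ and the local errors $\mathcal E$ are $O(\mathfrak n_x^2)$. Their derivatives of order $j\ge1$ are $O(\mathfrak n_xN^{2(j-1)/3})$, by the bounds following (3.6). Hence $Y_x=O(\mathfrak n_x^{-1})$, and its derivatives are $O(\mathfrak n_x^{-2}N^{2(j-1)/3})$.

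Each application of $\mathcal D$ thus costs at most $N^{2/3}$ and gains a factor $\mathfrak n_x^{-1}$. At rate $10^4$ we obtain:

- $U[B_x]=O(\mathfrak n_x)$, and its derivatives of order $j\ge1$ are $O(N^{2(j-1)/3})$;
- the remainder $r_x=N^{-10k}\mathcal D^{10k}B_x$ and its first $k$ derivatives are $O(N^{-2k})$.

In particular, $V_s=-\int U[B_x]\,dx$ has a Lipschitz constant independent of $N$. Solve
$$(\partial_s+V_s\cdot\nabla)W_s^\sharp=-\int r_x\,dx,\qquad W_0^\sharp=0,$$
along its flow. By Section 2.2, this flow sends Gibbs measures for $H^\flat$ to Gibbs measures for $H_s+W^\sharp_s$. The new remainder is $W^\sharp=W_1^\sharp$, and its global norms are $O(N^{-k})$.

We also need to differentiate this construction along a variation of $W^\flat$ with bounded force. Such a variation changes $B_x$ and $\mathcal E$ by $O(\mathfrak n_x)$ rather than $O(\mathfrak n_x^2)$. So the variations of $V_s$ and of its flow are bounded functions of the field. The same counting shows that the variation of $W^\sharp$ is $O(N^{-2})$ times the size of the given variation.

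For fixed $N$, all these functionals have bounded derivatives of every order $j\ge2$.

### 3.4 Hyperbolicity

For a variation of a state, put
$$\|\dot W\|_-=L^2|\mathcal J^\circ|+L^3|z|+\sum_{2\le i\le k}\iota_ic_i+N^{-1/10}\operatorname{glob}(\dot W^\flat)+N\operatorname{glob}(\dot W^\sharp).$$
The weights $1\gg\iota_2\gg\iota_3\gg\cdots$ are chosen after the $M_i$ and before $\varepsilon$.

**Proposition 3.6.** *The image of a state satisfies all conditions of Definition 3.1 except possibly $|\tau'|\le\eta$, and $\tau'=\lambda\tau+O(\eta/L)$. Along a curve of states,*
$$|\dot\tau'-\lambda\dot\tau|+\|\dot W'\|_-\le\tfrac1{10}\big(|\dot\tau|+\|\dot W\|_-\big).\tag{3.8}$$

*Proof.* First let $W=0$. Lemma 3.3 and the last identity in (2.6) show that $u^+$ and the new reference interaction have the same $1$- and $2$-jets, up to $o_N(1)$.

In general $w^+=u^++\int_0^1W_s^+ds$, where $W_s^+$ is computed with the interaction $u+sW$. Proposition 3.4 gives (3.4) for $w^+$, up to $o(\eta)$. It also bounds the deviation of the $2$-jet by $L^{-0.8}\sqrt\eta+C_\varepsilon\eta$.

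For a jet of order $i\ge3$, the lower jets $\mathcal J_lW$ with $l\ge3$ are multiplied by derivatives of $\Psi$ of order at most $i-2$. These depend only on $M_3,\dots,M_{i-1}$. The jets with $l\le2$ are $o(1)$. For the near norms, use $\nabla w^+=\mathcal A^*\mathbb E\nabla w(\Psi)$ and Lemma 3.3(3), with $k_0$ so large that $C_L(CL^{-1/2})^{k_0-1}\le\frac12$. In both cases the new coordinate is at most
$$\tfrac12M_i+C(L,k,M_3,\dots,M_{i-1})+o(1),$$
so the $M_i$ can be chosen successively.

The normalisation (3.6) changes the $1$-jet by $2t(\chi^2K+c'\chi^2)+o(t)+o_N(1)$, with $|c'|\le C$. It changes the other coordinates by $O(C_\varepsilon\eta)$. Afterwards $z=o(\eta)$ and $|\mathcal J^\circ|\le CL^{-4}\eta$. This proves the first claim.

For a variation, $\dot w^+=\mathbb E\dot W(\Psi)$, so Proposition 3.4 and (3.4) apply. The normalisation adds $\dot t\int\delta_{H^+}V^xdx$. This cancels $\dot z$ up to $o(1)$, and its higher coordinates are $O(C_M|\dot t|)$. The weights $\iota_i$ make the triangular terms small. The global terms are $o_N(1)$ by Section 3.3. This gives (3.8). ∎

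Choose a level $n_0$ at which $K,\chi,b$ differ from their limits by much less than $\eta^2$. On arrival at that level, use the level $\infty$ reference in Section 3.3. This changes the coordinates by $o(\eta)$, so Proposition 3.6 is unaffected. From then on the map is autonomous, independent of $J$, and covariant under Euclidean motions.

## 4 The fixed point and the scaling limit

### 4.1 The initial Hamiltonian and the fixed point

Given the spins, let $\varphi$ be Gaussian with mean $(1-\gamma\Omega)\sqrt\beta S$ and covariance $\gamma(1-\gamma\Omega)/N$. The joint Hamiltonian is
$$\tfrac12\langle\varphi,K_0\varphi\rangle+\frac1{2\gamma}\sum_x|\varphi_x-\sqrt\beta S_x|^2.$$
Thus the spins are independent given $\varphi$, and $\varphi$ is Gibbs with force
$$K_0\varphi+\gamma^{-1}\big(\varphi_x-O(\varphi_x)\big),\qquad O(\varphi_x)=\mathbb E[\sqrt\beta S_x\mid\varphi].$$

With $h=\sqrt\beta|\varphi_x|/\gamma$, the length of $\mathbb E[S_x\mid\varphi]$ is
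$$m_N(h)=\frac{I_{N/2}(Nh)}{I_{N/2-1}(Nh)}=\sum_i\frac{2Nh}{N^2h^2+j_i^2},$$
where $j_i>N/2-1$ are the positive zeros of the Bessel function of order $N/2-1$. Comparing with real $h$ shows that $|m_N(h)/h|\le C/\langle h\rangle$ on $|\operatorname{Im}h|<\langle\operatorname{Re}h\rangle/10$. Hence all derivatives of $O$, including those in $\beta$, are bounded uniformly in $N$, and they converge as $N\to\infty$.

By Laplace's method, the limit $m$ solves $m/(1-m^2)=h$. The limiting single-site force is therefore $\sigma\varphi_x$, where
$$\gamma(1-\gamma\sigma)+(1-\gamma\sigma)^2|\varphi_x|^2=\beta.\tag{4.1}$$
Here $\sigma$ is strictly increasing in $|\varphi_x|^2$ and strictly decreasing in $\beta$. It vanishes when $\beta=\beta_*$ and $|\varphi_x|^2=G(0)=\beta_*-\gamma$. Let $1/b_0$ be its derivative in $|\varphi_x|^2$ at this point.

Take this Hamiltonian as $H^\flat$ and apply the deformation of Section 3.3. We obtain a curve of states, parametrised by $\beta=\beta_*+O(\eta)$, along which $\tau$ runs through $[-\eta,\eta]$.

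By Proposition 3.6, some sub-arc of such a curve is mapped onto another such curve. Intersecting the nested sub-arcs gives a value $\beta_c$ whose trajectory consists of states for all time.

**Proposition 4.1** (Fixed point). *At level $\infty$ there is a Euclidean-invariant fixed state, with Hamiltonian $H_*$. Every trajectory that consists of states for all time converges to it exponentially.*

*Proof.* Consider two such trajectories. After one step their difference has finite norm, because $W$ has bounded force. By convexity, (3.8) applies to their difference.

If $|\tau_1-\tau_2|>\|W_1-W_2\|_-$ at some step, then this inequality persists and $|\tau_1-\tau_2|$ grows geometrically, which is impossible. So the reverse inequality always holds, and $\|W_1-W_2\|_-$ contracts by $\frac15$ at each step.

Applying this to a trajectory and its shift shows that it converges to a fixed point. Convergence at order $k$ follows by interpolation with the higher derivative bounds. Applying it to two trajectories shows that the limit is the same for all.

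Finally, start from the Euclidean-invariant curve $W^\flat=\frac\tau2\int\kappa_1|\chi\phi|^2$, with $\kappa_1$ as in (3.5). It contains such a trajectory, so the limit is Euclidean-invariant. ∎

### 4.2 Local operators

An *operator* is a local $O(N)$-equivariant tensor-valued functional. We require it and its first $k-1$ derivatives to be bounded, at rate $1$, by a multiple of
$$\mathfrak m^2=1+\int\langle y\rangle^{-4}|\phi(y)|^2dy.$$
Invariant operators are called *singlets*, and $\mathbb R^N$-valued ones are called *vectors*. We write $X(x)$ for a translate.

The flows above change $\mathfrak m$ by bounded factors, and $\mathfrak m(\Psi)$ has moments of the order of $\mathfrak m(\phi')$. So the global estimates of Section 3 hold with this weight. They also hold without it, and bounded operators stay bounded.

As before, represent an operator as $(X^\flat)^\Pi+X^\sharp$. Use the norm consisting of $c_1+\sum\iota_ic_i$ and the two global terms, with singlets taken modulo constants. Every operator has such a representation, with $X^\flat=0$.

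To renormalise $X$, first form $X^\flat=X^+\circ\Phi_t$. Put $\bar X_s=(1-s)X^\flat+s(X^\flat)^\Pi$. Then $(\partial_s+V_s\cdot\nabla)\bar X_s$ is an integral over $x$ of functionals that are supported in $\{\vartheta(x)\ne0\}$ and decay in $|x|$.

Apply (3.7) to them, and transport the remainders along the flow. This gives $X_s=\bar X_s+X_s^\sharp$, with $X_0^\sharp=0$ and $X_s^\sharp=O(N^{-2})$, and a local vector field $U_s$ such that
$$(\partial_s+V_s\cdot\nabla)X_s=\delta_{H_s+W_s^\sharp}U_s .\tag{4.2}$$
We put $\mathcal OX=X_1$. This linear map preserves expectations.

By Lemma 3.2(3), the map $\mathcal O$ also accepts functionals with only one derivative, and functionals of $\tilde\varrho\varphi$, at the cost of a constant $C_N$. Differentiating the construction shows that $\mathcal O$ is $C_N$-Lipschitz in the state.

**Lemma 4.2** (Leading spectrum). *At the fixed point:*

1. *$\mathcal O$ has norm at most $L^{-1.9}$ on singlets modulo constants.*
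2. *On vectors, $\mathcal O$ has a simple eigenvalue $L^{-\Delta}=L^{-1/2}+o(1)$. The eigenvector $O_*$ is bounded and invariant under spatial rotations and reflections. The rest of the spectrum has modulus at most $L^{-1}$.*

*Along the trajectory of $\beta_c$, the images $O^{(n)}$ of $O(\varphi_0)$ satisfy $L^{n\Delta}O^{(n)}\to cO_*$ for some $c>0$.*

*Proof.* Part 1 follows from Proposition 3.4 and Lemma 2.2.

For a vector $X$, regard $e\cdot X$ as an invariant functional of $\phi$ and of an additional unit vector $e$. In its jets, exactly one Gram variable is $e\cdot\phi$, and the linear response of this variable is $\mathcal A$. The proof of Proposition 3.4 therefore applies with one factor $\mathcal R$ replaced by $\mathcal A$, and it gives $\kappa=L^{-2}$. In (2.9), one more jet appears.

The $1$-jet is a function $g(x)$, and it is mapped to
$$\mathcal A^*g=L^{-1/2}\Big(\mathsf a\int g+O(L^{-1}|g|)\Big),$$
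whose integral is exactly $L^{-1/2}\int g$. Thus $L^{1/2}\mathcal O$ is within $C/L$ of a rank-one projection of norm at most $C$. This proves part 2.

The same estimate holds at every level. It shows that $\mathcal O$ preserves a cone $\|X\|\le C\int g$, which contains the initial operator. The maps converge exponentially along the trajectory, so the last claim follows. ∎

By part 1, the expectation of a singlet is the same under all Gibbs measures for $H_*$. The fields of a trajectory at level $n$ are tight by Proposition 3.5, and their limit points are Gibbs for $H_*$. In the $O(N)$-invariant case they therefore converge to a unique law of $\phi$. We denote its expectation by $\mathbb E_*$. It is Euclidean-invariant and is preserved by the renormalisation map.

### 4.3 Products of operators

From now on constants may depend on all parameters and on the number of points. We allow an operator to be based at a finite set, with decay measured from that set. The map $\mathcal O$ is bounded on such operators, uniformly over sets of a given cardinality.

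**Lemma 4.3** (Contact terms). *Let $X_1,\dots,X_r$ be operators, at most one of which is unbounded. Then*
$$\mathbb E\bigotimes_iX_i=\sum_\pi\mathbb E'\bigotimes_{I\in\pi}X_I ,$$
*where $\pi$ runs over the partitions of $\{1,\dots,r\}$ and $X_{\{i\}}=\mathcal OX_i$. For $|I|\ge2$, the operator $X_I$ depends only on $(X_i)_{i\in I}$, is based at the union of their base sets divided by $L$, and satisfies*
$$\|X_I\|\le Ce^{-c\sqrt{d_I}}\prod_{i\in I}\|X_i\|.$$
*Here $d_I$ is the largest distance between two complementary groups of these base sets.*

*Proof.* For the conditional expectation, this is the formula expressing moments through cumulants. Lemma 3.2(2) gives the decay of a cumulant, and interpolation with Lemma 3.2(3) gives the decay of its derivatives.

For the deformation, let $X_{I,s}$ solve
$$(\partial_s+V_s\cdot\nabla)X_{I,s}=-N^{-1}\sum_{i\in I}U_{i,s}\cdot\nabla X_{I\setminus\{i\},s},\qquad X_{I,0}=0\qquad(|I|\ge2).$$
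By (2.1) and (4.2), the expectation of $\sum_\pi\bigotimes_IX_{I,s}$ does not depend on $s$. Each term of $X_{I,s}$ joins all the base sets by decaying kernels. Composing the two expansions proves the lemma. ∎

Iterate the lemma. We say that operators *merge* when they first lie in a common block. A merge across distance $d$ at step $j$ costs a factor $e^{-c\sqrt{d/L^j}}$. Following the merged operator until its diameter is of order one costs only a power of $d/L^j$.

This gives the following *fusion bound*. Suppose that operators lie at mutual distances of order $L^n$ and that $\|\mathcal O^jX_i\|\le CL^{-j\Delta_i}$. Then after $n$ steps their product is replaced by one operator of norm at most $CL^{-n\sum\Delta_i}$.

**Corollary 4.4.** *Let $\ell=L^n$, and let $Y$ be an invariant contraction of $\bigotimes_{i\le r}O_*(\ell x_i)$, with the $x_i$ distinct. Let $X$ be a singlet with $\mathbb E_*X=0$ and $\|\mathcal O^jX\|\le CL^{-j\Delta_X}$. With $d=\min_i\langle x-\ell x_i\rangle$,*
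$$|\mathbb E_*X(x)Y|\le C\ell^{-r\Delta}\,d^{-\Delta_X}\min(1,\ell/d)^{1.9}.\tag{4.3}$$

*Proof.* If $d\le\ell$, fuse $X$ with the nearest $O_*$. This gives a vector of norm $O(d^{-\Delta_X-\Delta})$. Continue to scale $\ell$ using Lemma 4.2(2).

If $d>\ell$, fuse $Y$ into a singlet of norm $O(\ell^{-r\Delta})$. Its constant part does not contribute, because $X$ is centred. Continue to scale $d$ using Lemma 4.2(1).

In either case, earlier merges across the larger distance are summable by the estimate above. ∎

### 4.4 Convergence and non-Gaussianity

Lemma 4.3 shows that
$$\mathcal S_r(x_1,\dots,x_r)=\lim_{m\to\infty}L^{mr\Delta}\,\mathbb E_*\bigotimes_iO_*(L^mx_i)$$
exists locally uniformly. It is continuous, Euclidean-invariant, and covariant under dilation by $L$.

For the lattice model at distances of order $L^n$, first replace the spins by the operators $O(\varphi_x)$, using conditional independence. Then apply $n-m$ steps. After normalisation, the contact terms total at most $\sum_{j\ge m}C^je^{-c\sqrt{L^j}}$. As $n\to\infty$, the main term converges by Section 4.2. Letting $m\to\infty$ gives convergence to $\mathcal S_r$ along $\ell=L^n$.

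Next we check that $\mathcal S_2\ne0$. Normalise $O_*$ so that its $1$-jet $g$ has integral one, and put $\mathcal C(x)=\mathbb E_*O_*(0)\cdot O_*(x)$. For each component, the two-point contact terms in Lemma 4.3 carry a factor $1/N$ and involve only first derivatives. Hence
$$|L^{2\Delta}\mathcal C(Lx)-\mathcal C(x)|\le C_\varepsilon e^{-c\sqrt{|x|}},$$
with constants independent of $\eta$ and $N$.

By Proposition 3.5, $\mathcal C(x)-(g*G*g)(x)\to0$ as $N\to\infty$ and $\eta\to0$. Also $g*G*g\ge c/|x|$ for large $|x|$. Choose $|x|$ large in terms of $\varepsilon$, and then choose $\eta$ and $N$. Summing the errors gives $\operatorname{tr}\mathcal S_2(0,x)>0$.

Finally, consider two pairs of points, each of diameter one, at distance $D$ from each other. Contract the indices within each pair. Fusing each pair into a singlet and applying Lemma 4.2(1) gives
$$\Big|\sum_{a,b}\Big(\mathcal S_4^{aabb}(x_1,x_2,x_3,x_4)-\mathcal S_2^{aa}(x_1,x_2)\mathcal S_2^{bb}(x_3,x_4)\Big)\Big|\le CD^{-3.8}.$$
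Section 5 shows that $\mathcal S_2$ is a pure power. Wick's rule would therefore make the left-hand side of order $D^{-4\Delta}$. Since $4\Delta$ is close to $2$, the limit is not Gaussian.

## 5 Conformal covariance

Throughout this section we work at the fixed point.

### 5.1 The spectrum of singlets

We need a refinement of Lemma 2.2. Put
$$\mathfrak r(v)=b(0)-\int\big(\cos(p\cdot v)-\chi^2\big)\chi^2G^2\frac{dp}{(2\pi)^3},\qquad\mathfrak p_{ij}(v)=v_iv_j-c_\chi\delta_{ij}.$$
The constant $c_\chi$ is chosen so that $\operatorname{diag}(\chi\mathfrak p_{ij}\chi)=0$. Note that $\operatorname{diag}(\chi\mathfrak r\chi)=b(0)$.

**Lemma 5.1.** *In the variables $y=(x+x')/2$ and $v=x-x'$,*
$$\mathcal RX=\sigma(0)\,\mathfrak r(v)+\sum_{i,j}Q_{ij}\mathfrak p_{ij}(v)+y\cdot h(v)+O(L^{-4}\log L),$$
*where $Q=O(L^{-3})$, and $h=O(L^{-3}\log L)$ is even. The bounds allow fixed powers of $\langle y\rangle$ and $\langle v\rangle$, and they decay in the variables of $X$ as in Lemma 2.2.*

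*Proof.* By translation covariance, each derivative in $y$ gains a factor $L^{-1}$ in Lemma 2.2. It is therefore enough to take $y=0$. The function is then even in $v$.

The term $GDG$ is the integral of $\sigma(z)$ against $(\chi G)(v/2-z)\,(\chi G)(v/2+z)$, which is even in $z$. Replacing $\sigma(z)$ by $\sigma(0)$ produces the derivatives of $-\sigma(0)\mathfrak r$. We have
$$|\sigma(z)+\sigma(-z)-2\sigma(0)|\le CL^{-4}\min(|z|,L)^2.$$
By (2.2), this replacement changes the second $v$-derivatives by $O(L^{-3})$ and the fourth by $O(L^{-4})$. The second and fourth derivatives of $PDP$ and of $\mathcal AX\mathcal A^*$ obey the same bounds. For $|z|>L$ we keep $GDG-PDP$ together, which gives the stated decay.

Taylor's formula now proves the claim up to an additive constant. That constant is fixed by
$$\operatorname{diag}(\chi\,\mathcal RX\,\chi)(0)=(b\sigma)(0)=b(0)\sigma(0)+O(L^{-4}).\qquad∎$$

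For a singlet $X$, write $X[\mathfrak r]=\frac12\iint\mathcal J_1X\,\mathfrak r(x-x')$. Define $X[\mathfrak p]$ in the same way, with $\mathfrak p=\sum_i\mathfrak p_{ii}$. A *scalar* is a singlet that is invariant under the spatial group $O(3)$.

Consider the scalar $\mathsf E=\delta_{H^\flat}V^0$, with $V^0$ from (3.5). Up to $o(1)$, its $1$-jet sends a kernel $Y$ to
$$\Big(\chi^2\big(KY+\chi(\Lambda\operatorname{diag}\chi Y\chi)\chi G\big)\Big)(0,0).$$
In particular $\mathsf E[\mathfrak p]=-6+o(1)$.

On scalars we modify $\mathcal O$. Before the deformation, subtract from $X^\flat$ the multiple of $\mathsf E$ that makes $X^\flat[\mathfrak p]=0$. By (2.1), this only adds contact terms $N^{-1}V^0\cdot\nabla X_j$. So Lemma 4.3 and Corollary 4.4 remain valid.

**Proposition 5.2.**

1. *If a family of singlets transforms as a spatial vector or as a symmetric traceless matrix, then $\|\mathcal O^jX\|\le CL^{-2.9j}$.*
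2. *There is a centred scalar $\sigma_*$ with $\mathcal O\sigma_*=L^{-\Delta_\sigma}\sigma_*$ and $|\Delta_\sigma-2|\le0.1$. Every centred scalar has the form $\alpha\sigma_*+\hat X$, where $\|\mathcal O^j\hat X\|\le CL^{-3.4j}$.*

*Proof.* By Proposition 3.4, only the $1$-jets matter, up to an error of norm $CL^{-3.8}$.

In case 1, symmetry gives $X[\mathfrak r]=0$, so Lemma 5.1 bounds the new $1$-jet by $CL^{-3}\log L$.

For a scalar, the term $y\cdot h(v)$ drops out by parity, and the quadratic term is proportional to $X[\mathfrak p]$. After one step $X[\mathfrak p]=0$. On this subspace, (2.6) shows that the new $1$-jet is
$$Y\mapsto L^{-2}X[\mathfrak r]\,(\Lambda\operatorname{diag}\chi Y\chi)(0)+O(L^{-4}\log L).$$
The functional $(\Lambda\operatorname{diag}\chi Y\chi)(0)$ equals $1$ at $\mathfrak r$ and $0$ at $\mathfrak p$. Hence the subtracted multiple of $\mathsf E$ is $O(L^{-4}\log L)$. So $L^2\mathcal O$ is within $CL^{-1.8}$ of a rank-one projection of bounded norm, and case 2 follows. ∎

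### 5.2 The Ward identity

Put $\tilde\phi=\tilde\varrho\varphi$. For a smooth, compactly supported vector field $f$ on $\mathbb R^3$, let $V_f=\tilde\varrho(f\cdot\partial\tilde\phi)$. Then
$$\delta_{H_*}V_f=\int f\cdot\mathsf P+\text{const},\qquad\mathsf P_i=(K\tilde\phi+\varrho\nabla w)\cdot\partial_i\tilde\phi.$$
Write $\mathsf P(x)=\int\mathsf p(x,y)\,dy$, where
$$\mathsf p(x,y)=\int_0^1(\nabla_y\mathsf P(x))(t\tilde\phi)\cdot\tilde\phi(y)\,dt.$$
This is a singlet that decays in $|x-y|$.

Euclidean invariance of $H_*$ gives $\int f(x)\cdot\mathsf p(x,y)\,dx=0$ for every $y$ and every infinitesimal Euclidean motion $f$. Expand a general $f$ around $y$, and subtract expectations. We obtain
$$\delta_{H_*}V_f=\int\Big(\varsigma(y)\Theta(y)+\sum_{i,j}\Sigma_{ij}(y)T_{ij}(y)+X_f(y)\Big)dy.\tag{5.1}$$
The terms are as follows.

- $\varsigma=\frac13\operatorname{div}f$, and $\Theta$ is a centred scalar.
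- $\Sigma$ is the symmetric traceless part of $\partial f$, and $T$ is a symmetric traceless matrix of singlets.
- $X_f(y)$ is a centred singlet whose norm is bounded by a weighted supremum of $|\partial^2f|$ near $y$.

Where $f$ is a conformal vector field, $\Sigma=0$ and $f$ is a quadratic polynomial. There $X_f=\partial\varsigma\cdot\mathcal V$ for a fixed spatial vector $\mathcal V$ of singlets, up to tails that decay with the distance to the rest of space.

Let $Y$ be as in Corollary 4.4. By (2.1),
$$\mathbb E_*[Y\,\delta_{H_*}V_f]=N^{-1}\mathbb E_*[V_f\cdot\nabla Y].\tag{5.2}$$
Write $\Theta=\alpha\sigma_*+\hat\Theta$ as in Proposition 5.2. We first show that the slowly decaying part of $\Theta$ is harmless.

**Claim 5.3.** *With $d$ as in Corollary 4.4,*
$$|\alpha\,\mathbb E_*\sigma_*(x)Y|\le C\ell^{-r\Delta}e^{-c\sqrt{\min(d,\ell)}}.$$

*Proof.* As in Section 4.4, the limit
$$\mathcal S_\sigma(x)=\lim_{\ell=L^n\to\infty}\ell^{\Delta_\sigma+r\Delta}\,\mathbb E_*\sigma_*(\ell x)Y$$
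exists for $x\notin\{x_i\}$.

Apply (5.2) to $\ell f(\cdot/\ell)$, with $f$ supported away from the $x_i$, and multiply by $\ell^{r\Delta}$. The right-hand side tends to zero. On the left, $\sigma_*$ contributes
$$\alpha\,\ell^{3-\Delta_\sigma}\Big(\int\varsigma\,\mathcal S_\sigma+o_\ell(1)\Big).$$
All other terms are $O(\ell^{0.1})$, by (4.3). Hence $\alpha\int(\operatorname{div}f)\,\mathcal S_\sigma=0$ for all such $f$. So $\alpha\mathcal S_\sigma$ is constant. It vanishes at infinity by (4.3), and is therefore zero.

Consequently $\alpha\,\mathbb E_*\sigma_*(x)Y$ is a telescoping sum over the dilations of the configuration by $L^j$, $j\ge1$. The $j$-th term consists of the contact terms of one step, multiplied by $L^{j(\Delta_\sigma+r\Delta)}$. By Lemma 4.3 and the fusion bound, it is at most $C^j\ell^{-r\Delta}e^{-c\sqrt{L^j\min(d,\ell)}}$ when $d\ge2$. The case $d<2$ follows from (4.3). ∎

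### 5.3 Proof of Theorem 1.1

Let $f$ be a conformal vector field, with $\varsigma=\frac13\operatorname{div}f$. Apply (5.2) to $\ell f(\cdot/\ell)$, smoothly cut off at distance $D=\ell^{10}$. Multiply by $\ell^{r\Delta}$ and let $\ell=L^n\to\infty$. Let $\mathcal S$ be the contraction of $\mathcal S_r$ that corresponds to $Y$. We estimate the terms of (5.1) by (4.3) and Proposition 5.2.

*The cut-off region.* Here the first and second derivatives of the vector field are $O(D/\ell)$ and $O(1/\ell)$. The terms $T$ and $X_f$ contribute at most
$$CD^3\Big(\frac D\ell D^{-2.9}+\frac1\ell D^{-1.9}\Big)\Big(\frac\ell D\Big)^{1.9}\le C\ell^{0.9}D^{-0.8}\to0.$$

*The spatial vector $\mathcal V$.* Its contribution is at most
$$C\ell^{-1}\int d^{-2.9}\min(1,\ell/d)^{1.9}dx\le C\ell^{-0.9}\to0.$$

*The scalar $\Theta$.* By Claim 5.3 and the exponent $3.4$, the region $d\ge d_0$ contributes $O(d_0^{-0.4})+o_\ell(1)$. For fixed $v$, the product $\Theta(v)O_*(0)$ is a vector. By Lemma 4.2, it acts in the limit as a multiple of $O_*$. Dominated convergence shows that the total contribution tends to $c'\sum_i\varsigma(x_i)\,\mathcal S$, where $c'$ does not depend on $f$ or on the points.

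*The right-hand side of (5.2).* Expand the vector field at $\ell x_i$. Its translation part gives $f(x_i)\cdot\partial_{x_i}$. Its rotation part annihilates $O_*$. Its dilation part gives $\varsigma(x_i)$ times a fixed vector, which again acts as a multiple of $O_*$. Its quadratic part gives a vector of norm $O(1/\ell)$.

Altogether, in the sense of distributions on distinct points,
$$\sum_i\big(f(x_i)\cdot\partial_{x_i}+c''\varsigma(x_i)\big)\,\mathcal S=0,$$
with a constant $c''$ that is independent of $f$. Taking $f(x)=x$ and comparing with covariance under dilation by $L$ gives $c''=\Delta$, since $\mathcal S_2\ne0$. Invariant contractions determine the invariant tensor $\mathcal S_r$, so the same equations hold for $\mathcal S_r$.

The orientation-preserving Möbius transformations that keep all $x_i$ finite form a connected set, since their complement has codimension three. Integrating the equations over this set and using reflection invariance proves part 2 of the theorem.

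In particular $\mathcal S_r$ is homogeneous. Locally uniform convergence along $\ell=L^n$ therefore gives convergence along all $\ell\to\infty$. Rescaling $O_*$ normalises $\mathcal S_2$. The parameters can be chosen to work for all the given couplings at once, and these then share the same fixed point. This proves part 1.

Part 3 was proved in Section 4.4. Finally, $\Delta=\frac12+o(1)$ and $\beta_c=\beta_*+O(\eta)$. Letting $\varepsilon$ and $\eta$ tend to zero sufficiently slowly with $N$ proves part 4. ∎

## Appendix A. Proof of Proposition 3.5

### A.1 Coercivity

Let $\omega$ be proportional to $e^{-\alpha\sqrt{|x|+R_0}}$, with $\alpha=10^6$ or $4\cdot10^6$ and with $R_0$ large in terms of $L,\varepsilon_1$. We claim that
$$\int\omega(y)\mathcal E(y,y)\,dy\ge c_L\int\omega|\phi|^2-C_L .\tag{A.1}$$
The inequality is linear in the Hamiltonian, so it suffices to treat the two ends of the segment $H_s$. Forces bounded by $1$ can be absorbed. This disposes of $(W^\flat)^\Pi$, of $W^\sharp$, and of the normalisation term in (3.6).

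For $u$, the first part of (2.4) bounds $\int\omega\,\phi\cdot\nabla u$ below by $c\varepsilon_1\int\omega|\chi\phi|^2-C_L$, up to small commutators. Since $K+c\varepsilon_1\chi^2$ is bounded below, (A.1) follows. For the initial Hamiltonian it holds because $O$ is bounded.

For $w^+$, write $a=\Psi-\zeta$ in the identity $\langle\phi',\nabla w^+\rangle=\mathbb E\langle a,\nabla w(\Psi)\rangle$, and insert the weight. In weighted $L^2$, equation (3.1) gives $\|\zeta\|\le CL^2\varepsilon_1\|\chi\Psi\|+C_L$. Thus the contribution of $u$ is at least
$$(c\varepsilon_1-CL^2\varepsilon_1^2)\|\chi\Psi\|^2-C_L\ge c_L\|\chi'\phi'\|^2-C_L.$$
This proves (A.1), and hence part 1 of the proposition.

### A.2 The limiting equations

Suppose that part 2 fails. Then there is a sequence with $\eta\to0$ and $N\to\infty$ along which:

- $\mathfrak n_0$ is bounded;
- $\mathcal E\to0$ locally;
- $|\hat q|_z\ge\varepsilon$ for some $|z|\le R$.

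The kernels are band-limited, so we can pass to a local limit of $q$ and of $D=\mathsf Tw_s$. Apply (A.1) at every centre, with the faster decaying weight. It shows that $|q|\le C_L$. By (2.7),
$$(K+\varrho^2D)\,q=\varrho^2 .\tag{A.2}$$

Let $\theta(x)=(1+|\mu x/C_2|^2)^{-1}$, with $C_2$ large and $\mu$ small. Write $\operatorname{tr}_\theta X=\int\theta^2X(x,x)\,dx$. We claim that
$$\|D\|_{\theta,*}\le C_\varepsilon\|\hat q\|_\theta,\qquad\operatorname{tr}_\theta(D\hat q)\ge c_L\int\theta^2s^2-C_M\varepsilon\|\hat q\|_\theta^2 .\tag{A.3}$$
Again it suffices to treat the ends of the segment. For $u+(W^\flat)^\Pi$, the claim follows from (2.4) and Lemma 2.3. For the initial Hamiltonian it follows from (4.1). Since $t\to0$ in (3.6), only $w^+$ remains.

For this case, let primes denote the limits for $w^+$, and let $q,D$ denote the limits for the corresponding field $\Psi$. The latter are bounded and satisfy (A.3). Put $p=\mathcal Aq'\mathcal A^*$ and $\mathsf S=(1+D\Gamma)^{-1}D$. By (3.2),
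$$D'=\mathcal A^*\mathsf S\mathcal A,\qquad q=\Gamma-\Gamma\mathsf S\Gamma+(1-\Gamma\mathsf S)\,p\,(1-\mathsf S\Gamma).$$
Using $D(1-\Gamma\mathsf S)=\mathsf S$, we find
$$\operatorname{tr}\mathsf S(p-P)=\operatorname{tr}D\hat q+\operatorname{tr}(D\Gamma\mathsf S\,G)+\operatorname{tr}(\mathsf S\Gamma\mathsf S\,p).$$
The last two terms are non-negative, because
$$D\Gamma\mathsf S=D\Gamma^{1/2}(1+\Gamma^{1/2}D\Gamma^{1/2})^{-1}\Gamma^{1/2}D\ge0.$$
Every term in this computation is at least quadratic in $(D,\hat q')$. Inserting the weight therefore costs an arbitrarily small multiple of $\|D\|_*^2+\|\hat q'\|^2$. Here and below we suppress the weights, which are rescaled between the two levels.

By (3.3), $\|\hat q-\mathcal A\hat q'\mathcal A^*\|\le C_L\|D\|_*$. Also $\|D\|_*\le C_L\|s\|+C_M\varepsilon\|\hat q\|$. Hence
$$\|\hat q\|\le C_L(\|s\|+\|\hat q'\|),\qquad\|s'\|\le C_L\|s\|+C_M\varepsilon\|\hat q'\|,$$
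$$\operatorname{tr}(D'\hat q')\ge c_L\|s\|^2-C_M\varepsilon\|\hat q'\|^2.$$
This gives the second inequality in (A.3) for $w^+$. Together with $\|D'\|_*\le C_\varepsilon\|D\|_*$, it also gives $\|s\|\le C_\varepsilon\|\hat q'\|$, and thus the first inequality.

### A.3 The Liouville theorem

**Lemma A.1.** *A bounded positive semi-definite kernel $q$ that satisfies (A.2) and (A.3) equals $G$.*

*Proof.* Write $q(x,y)=\phi(x)\cdot\phi(y)$, with $\phi$ bounded in a Hilbert space. We first show that $\hat q$ has finite energy, and then that it vanishes.

Put
$$K_\mu=K+\mu^2\chi^2,\qquad G_\mu=\varrho^2/K_\mu,\qquad D_\mu=D-\mu^2\chi^2,\qquad f=K_\mu^{-1}\varrho D_\mu\phi.$$
By (A.2), $(q-G_\mu)(x,y)=-\varrho f(x)\cdot\phi(y)$. In three dimensions,
$$G_\mu-G=-c_\mu+O(\mu^2\langle x\rangle),\qquad0\le c_\mu\le C\mu,$$
and the gradient of $G_\mu-G$ is $O(\mu^2\langle x\rangle)$.

Let $\mathcal F=\int\theta^2(|\partial f|^2+\mu^2|f|^2)$. The gradient of $\hat q$ in either variable is controlled by $\partial f$, and its smeared diagonal is $s$. Integrating along segments gives
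$$\|\hat q\|_\theta^2\le C_L\Big(\mathcal F+\int\theta^2s^2\Big)+O(\mu).\tag{A.4}$$

On the other hand,
$$\operatorname{tr}_\theta D_\mu(G_\mu-q)=\int\theta^2D_\mu\phi\cdot\varrho f.$$
For large $C_2$, this is at least $c\mathcal F$ minus an arbitrarily small multiple of $\|\hat q\|_\theta^2$, up to $O(\mu)$. Expanding the left-hand side gives
$$\operatorname{tr}_\theta D_\mu(G_\mu-q)=-\operatorname{tr}_\theta(D\hat q)-c_\mu\langle\varrho^2\theta,D\varrho^2\theta\rangle+O\big(1+\mu^{1/2}\|\hat q\|_\theta\big),$$
where we used $\int\theta^2=O(\mu^{-3})$.

By (A.2), $\varrho^2K+\varrho^2D\varrho^2=(K+\varrho^2D)\,q\,(K+D\varrho^2)\ge0$. So the middle term is at most $c_\mu\langle\theta,\varrho^2K\theta\rangle=O(1)$. Combining this with (A.3) and (A.4), for small $\varepsilon$ we obtain
$$\mathcal F+\|\hat q\|_\theta^2=O(1)\qquad\text{as }\mu\to0.$$

Thus $\hat q$ and $D$ have finite norms for $\theta=1$. Along a subsequence, $\partial f$ converges weakly to $\partial f_0\in L^2$, where $Kf_0=\varrho D\phi$. By the Sobolev inequality we can take $f_0\in L^6$. Then
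$$\hat q(x,y)=-\varrho f_0(x)\cdot\phi(y)+h(y)$$
for some function $h$.

Letting $x\to\infty$ shows that $h(y)=\phi_\infty\cdot\phi(y)$, where $\phi_\infty$ is a weak limit of $\phi(x)$. Taking $x=y\to\infty$ shows that $h\to0$. Hence $\phi_\infty=0$ and $h=0$.

Integration by parts, justified by Hardy's inequality, now gives $\operatorname{tr}D\hat q=-\langle f_0,Kf_0\rangle$. By (A.3) and (A.4) with $\theta=1$,
$$c_L\big(\|\partial f_0\|^2+\|s\|^2\big)\le C_M\varepsilon\|\hat q\|^2\le C_M\varepsilon\,C_L\big(\|\partial f_0\|^2+\|s\|^2\big).$$
For small $\varepsilon$ this forces $\hat q=0$. ∎

The lemma contradicts $|\hat q|_z\ge\varepsilon$, which proves part 2 of Proposition 3.5.

For the final assertion, let the field be Gibbs for a state. Apply (2.1) with the vector field $\varrho(\omega\phi)$ and with powers of $\mathfrak n_x$. By (A.1), all moments of $\mathfrak n_x$ are bounded. Applying (2.1) with $F$ a bounded function of $\mathcal E(y,z)$ then shows that $\mathcal E\to0$ in probability. Every limit of $q$ therefore satisfies (A.2) and (A.3), and equals $G$ by Lemma A.1. ∎
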